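\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{On creating convexity for product measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a subset $A$ of $\R^n$, write $A^{\oplus q}$ for its $q$-fold Minkowski sum. We show that if $\mu$ is a product of centred log-concave measures on the line and $A$ is a symmetric set with $\mu(A)\ge\alpha$, then $A^{\oplus q}$ contains a convex set of measure at least $1-\varepsilon$, where $q$ depends only on $\alpha$ and $\varepsilon$. Thus Talagrand's convexity conjecture, proved for Gaussian measure by Hua, Song and Tudose, holds uniformly over all log-concave product measures, including the cube and the exponential measure. We deduce this from a characterisation, valid on every finite product space, of the random vectors that are sums of boundedly many dependent, randomly weighted samples. The proof combines a splitting of bounded martingales with an information-theoretic agreement test.
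\end{abstract}

\maketitle

\section{Introduction and overview}

\subsection{Background}
For a subset $A$ of $\R^n$, let
\[
A^{\oplus q}:=\{s_1+\cdots+s_q: s_j\in A\},
\]
and call $A$ balanced if $[-1,1]A=A$. In a paper entitled \emph{Are all sets of positive measure essentially convex?}, Talagrand \cite{T95} asked whether a number of additions independent of $n$ turns every large set into one containing a large convex set. He made this a precise conjecture for the standard Gaussian measure $\gamma_n$; see also \cite{T10}.

Johnston \cite{J} showed that the answer is negative if sums are replaced by convex combinations, even when one may combine on the order of $\sqrt{\log\log n}$ points. For sums, Song \cite{song} recast the conjecture as a statement about dependent Gaussian vectors, and Hua, Song and Tudose then proved it. To state their result, write $X\preceq Y$ if $\E\varphi(X)\le\E\varphi(Y)$ for every convex function $\varphi$. Say that $X$ is a \emph{sum of $q$ copies of $Y$} if it has the law of $Y^1+\cdots+Y^q$, where each $Y^j$ has the law of $Y$ and the $Y^j$ are coupled in some way.

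\begin{thm}[Hua, Song and Tudose \cite{HST}]\label{thm:HST}
If $G$ has law $\gamma_n$ and $X\preceq G$, then $X$ is a sum of three copies of $G$. Consequently, if $A$ is closed and $\gamma_n(A)>5/6$, then $4(A+A+A)$ contains a convex set of Gaussian measure at least $1/2$.
\end{thm}

The dilation has since been removed by Mazhar \cite{mazhar} and by Ercan \cite{ercan}. These results do not transfer to other measures by a change of variables, since a nonlinear map does not respect sums. Nor can one simply pass through Gaussian summands. A Gaussian vector is not a finite sum of uniform vectors on a cube, and an exponential vector is not a finite sum of Gaussian vectors. The question in Talagrand's title thus leads to the following one.

\begin{question}
For which measures other than $\gamma_n$ does a bounded number of additions create convexity? Does it do so for the cube, or for the exponential measure?
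\end{question}

Our main result gives a positive answer for every log-concave product measure, with a number of additions that depends neither on the dimension nor on the factors. Throughout, a log-concave measure is a probability measure with a log-concave density.

\begin{thm}\label{thm:main}
For all $\alpha,\varepsilon\in(0,1)$ there is an integer $q=q(\alpha,\varepsilon)$ with the following property. Let $\mu=\mu_1\otimes\cdots\otimes\mu_n$, where each $\mu_i$ is a centred log-concave measure on $\R$, and let $A$ be a Borel set with $\mu(A)\ge\alpha$. Then $(A-A)^{\oplus q}$ contains a symmetric compact convex set $K$ with $\mu(K)\ge1-\varepsilon$. In particular, if $A$ is symmetric then $K\subseteq A^{\oplus 2q}$.
\end{thm}

The conclusion passes to linear images of $\mu$, and so holds for the law of any sum $\sum_i\xi_iv_i$ with independent centred log-concave coefficients $\xi_i$. It also passes to $\ell_p$ balls.

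\begin{cor}\label{cor:lp}
Let $\mu$ be the uniform measure on the unit ball of $\ell_p^n$, where $1\le p\le\infty$. If $A$ is a balanced Borel set with $\mu(A)\ge\alpha$, then $A^{\oplus q}$ contains a convex set of measure at least $1-\varepsilon$, where $q$ depends only on $\alpha$ and $\varepsilon$.
\end{cor}

As in the Gaussian case, the geometric statement follows from a probabilistic one.

\begin{thm}\label{thm:sums}
There is a universal integer $q$ such that, if $Y$ has independent symmetric log-concave coordinates and $X\preceq Y$, then $X$ is a sum of $q$ copies of $Y$.
\end{thm}

Conversely, a sum of $q$ copies of $Y$ is dominated by $qY$, so Theorem \ref{thm:sums} describes the convex order up to a universal constant. We explain in Section \ref{sec:discussion} why a form of log-concavity of the tails is necessary.

Theorem \ref{thm:sums} rests in turn on a result about arbitrary product spaces. Let $\Omega=\Omega_1\times\cdots\times\Omega_n$ be finite, and let $\mu=\mu_1\otimes\cdots\otimes\mu_n$ be a probability measure on $\Omega$ with full support. A \emph{sample} is a random point with law $\mu$. Put $\cI:=\{(i,a):1\le i\le n,\ a\in\Omega_i\}$. For $y\in\Omega$, let $\delta_y\in\R^{\cI}$ be the indicator of $\{(i,y_i):i\le n\}$. For $u\in\R^n$, let $u\delta_y$ have entry $u_i$ at $(i,y_i)$ and zeros elsewhere. We also regard $\mu$ as the vector $(\mu_i(a))\in\R^\cI$, and set $\|\theta\|_\mu^2:=\ip{\theta^2}{\mu}$. Products, absolute values and inequalities of vectors are understood entrywise.

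From now on $U$ denotes a uniform random vector in $[-1,1]^n$, and $\sigma$ a uniform random vector in $\{-1,1\}^n$. A \emph{marked sample} is a vector $U\delta_Y$, where $Y$ is a sample independent of $U$. We say that a random vector $X$ in $\R^\cI$
\begin{itemize}
\item is \emph{covered by $m$ samples} if it can be coupled with samples $Y^1,\ldots,Y^m$ so that $|X|\le\delta_{Y^1}+\cdots+\delta_{Y^m}$;
\item is \emph{Bernstein with constant $m$} if $\E\exp\ip{\theta}{X/m}\le\exp\|\theta\|_\mu^2$ whenever $\|\theta\|_\infty\le1$.
\end{itemize}
A sum of $m$ marked samples has both properties. The next theorem says that there is no further obstruction.

\begin{thm}\label{thm:product}
For every $m\ge1$ there is an integer $q(m)$, independent of $n$, $\Omega$ and $\mu$, such that every random vector that is covered by $m$ samples and is Bernstein with constant $m$ is a sum of $q(m)$ marked samples.
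\end{thm}

When each $\Omega_i$ is a single point, this says that every centred subgaussian vector with values in the cube is a sum of boundedly many copies of $U$. The theorem also has a combinatorial form. Call a random point $x$ of $\Omega$ \emph{$k$-spread} if
\[
\PP(x_i=a_i\text{ for all }i\in J)\le\prod_{i\in J}k\mu_i(a_i)\qquad\text{for all }a\in\Omega,\ J\subseteq[n].
\]

\begin{cor}\label{cor:shuffle}
Suppose that $x$ is $k$-spread and that $\delta_x-\mu$ is Bernstein with constant $k$, where $k$ is a positive integer. Then there are samples $Y^1,\ldots,Y^q$ and $Z^0,\ldots,Z^q$, with $q$ depending only on $k$, such that
\[
\delta_x+\delta_{Y^1}+\cdots+\delta_{Y^q}=\delta_{Z^0}+\cdots+\delta_{Z^q}.
\]
\end{cor}

For example, let $x$ be a uniform random permutation of $[n]$, and let $\mu$ be uniform on $[n]^n$. The hypotheses hold with $k=4$, by the bound $(n-j)!/n!\le(e/n)^j$ and the inequality $\E\prod_ig_i(x_i)\le\prod_i\|g_i\|_{L^2(\mu_i)}$ of \cite{CLL}. So a random permutation can be coupled with boundedly many uniform random maps $[n]\to[n]$ in such a way that redistributing their values at each point produces only uniform random maps.

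\subsection{Overview of our proof}
An approximate representation can be improved by spending further summands on its error, but the number of summands then grows with the accuracy. Our task is to reach an exact representation with a fixed number of them. We do so in three steps.

The first step treats the cube.

\begin{thm}\label{thm:cube}
There is a universal integer $q$ such that every finitely valued random vector $W\preceq\sigma$ is a sum of $q$ copies of $U$.
\end{thm}

A coupling from \cite{HST} reduces this to the case where $W$ is the endpoint of a bounded martingale with bounded covariance. In the Gaussian argument one adds and subtracts a second martingale, to obtain two Brownian motions. These leave the cube. We instead split the martingale into $25$ pieces, each with orthogonal coordinates, and steer the increments among the pieces so that all of them stay bounded.

The second step is Theorem \ref{thm:product}. We fix in advance a bounded family of samples, which we call carriers. By Theorem \ref{thm:cube}, a carrier $S$ can represent any vector $W\delta_S$ such that $W\preceq\sigma$ conditionally on $S$. The vectors that the carriers represent jointly form a convex set, so it suffices to test $X$ against a random linear functional $\theta$. The distributional Bernoulli theorem of Liu and Zadik \cite{LZ} gives each carrier a short description of the part of $\theta$ that it sees. We choose the carriers to overlap, and prove that these local descriptions can be merged into one global description. Chaining along the global descriptions then bounds $\E\ip{\theta}{X}$.

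The third step deduces Theorem \ref{thm:sums}. We write each coordinate of $X$ as a bounded weight times an integer scale, and apply Theorem \ref{thm:product} to the product space of scales. Log-concavity of the tails provides the covering. The Bernstein condition may fail, but we restore it by a correction that changes each coordinate of $X$ by a bounded amount.

We now show how the geometric results follow. The first part of the argument is the Hahn--Banach argument of Talagrand presented in \cite{HST}.

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:sums}]
After rescaling, each $\mu_i$ has variance one. Let $Y,Y'$ be independent with law $\mu$. Then $Z:=Y-Y'$ has independent symmetric log-concave coordinates, and $Y\preceq Z$. Let $q_0$ be the integer in Theorem \ref{thm:sums}, and put $\eta:=\varepsilon/(3q_0)$.

Suppose first that $B$ is compact with $\mu(B)\ge1-\eta$, and let $D:=(B-B)^{\oplus q_0}$. Theorem \ref{thm:sums} and a union bound give
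\begin{equation}\label{eq:hit}
\PP(X\notin D)\le2q_0\eta\qquad\text{whenever }X\preceq Z.
\end{equation}
On continuous functions of at most linear growth, define the sublinear functional
\[
p(g):=\inf\{\E\varphi(Z):\varphi\text{ convex},\ \varphi\ge g\}.
\]
Let $g_k:=\min(1,k\,\mathrm{dist}(\cdot,D))$. By the Hahn--Banach theorem there is a linear functional $\ell\le p$ with $\ell(g_k)=p(g_k)$. It is positive, it satisfies $\ell(1)=1$, and $\ell((\|x\|_2-R)_+)\to0$ as $R\to\infty$. Hence $\ell(g)=\E g(X)$ for some random vector $X$, and $\ell\le p$ implies $X\preceq Z$. By \eqref{eq:hit}, $p(g_k)\le2q_0\eta$.

There is therefore a convex $\varphi_k\ge g_k$ with $\E\varphi_k(Y)\le\E\varphi_k(Z)\le\varepsilon$. We may take it to be even, since $g_k$ is even and $Z$ is symmetric. The closure of $\{\varphi_k<1\}$ is symmetric and convex, lies within distance $1/k$ of $D$, and has measure at least $1-\varepsilon$. A subsequential Hausdorff limit of these sets is a symmetric compact convex set $K\subseteq D$ with $\mu(K)\ge1-\varepsilon$.

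It remains to find such a $B$ with $B-B\subseteq(A-A)^{\oplus r}$, where $r=r(\alpha,\varepsilon)$. Halving $\alpha$, we may assume that $A$ is compact. The $\mu_i$ have universally bounded densities and Poincar\'e constants \cite{bobkov}, and the Poincar\'e inequality tensorises. Applying it to $\min(R,\mathrm{dist}(\cdot,A))$ shows that the closed $R$-neighbourhood $B$ of $A$ has $\mu(B)\ge1-C/(\alpha R^2)$. So it suffices to show that a bounded sum of copies of $A-A$ contains a centred ball whose radius depends only on $\alpha$.

A convolution of three densities of total variation at most $b$ has Fisher information at most $3b^2/2$ \cite{BCG}. Thus the product measure $\nu:=\mu*\mu*\mu$ satisfies $|\nu(F+v)-\nu(F)|\le C\|v\|_2$ for every Borel set $F$. Take $F:=A^{\oplus3}$, so that $\nu(F)\ge\alpha^3$, and let $k:=\lceil2/\alpha^3\rceil$. If $\|v\|_2\le c\alpha^3/k$, each of the sets $F+jv$ with $0\le j\le k$ has measure at least $\alpha^3/2$, so two of them meet. Hence $jv\in(A-A)^{\oplus3}$ for some $1\le j\le k$. As $0\in A-A$, it follows that $k!\,v\in(A-A)^{\oplus3k!}$, as required.
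\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lp}]
The case $p=\infty$ is contained in Theorem \ref{thm:main}. Otherwise, let $Z$ have independent coordinates with density proportional to $e^{-|t|^p}$, let $E$ be an independent standard exponential variable, and put $\rho:=(\|Z\|_p^p+E)^{1/p}$. Then $Z/\rho$ has law $\mu$ \cite{BGMN}. Since $\rho^p$ has a gamma law with shape at least one, there are $r>0$ and an integer $M=M(\alpha,\varepsilon)$ with $\PP(r/M\le\rho\le r)\ge1-\min(\alpha,\varepsilon)/2$. As $A$ is balanced, $\PP(Z\in rA)\ge\alpha/2$. Theorem \ref{thm:main} gives a symmetric convex $K\subseteq(rA)^{\oplus q}$ with $\PP(Z\in K)\ge1-\varepsilon/2$. The set $(M/r)K\subseteq A^{\oplus Mq}$ has $\mu$-measure at least $1-\varepsilon$.
\end{proof}

\subsection{Further discussion and related work}\label{sec:discussion}
Independence alone does not suffice in Theorem \ref{thm:sums}. Let the $Y_i$ be independent copies of a symmetric integrable variable, put $N(t):=-\log\PP(|Y_1|>t)$, and suppose that the conclusion holds with the same $q$ for all $n$. The vector $\E[Y\mid\sum_iY_i]$ is dominated by $Y$. Its coordinates are all equal, and exceed $t$ in modulus with probability at least $e^{-N(nt)}/2$. On that event, one of the $q$ summands has at least $n/q$ coordinates exceeding $t/q$ in modulus. A union bound gives
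\[
N(nt)\ge\frac nqN(t/q)-n-\log(2q).
\]
Up to constants, this is the inequality $N(nt)\ge nN(t)$ satisfied by log-concave tails. It excludes every law without an exponential moment.

Talagrand also posed discrete convexity problems, with unions in place of sums. Li \cite{li} solved the fractional version, and the integral version is settled in \cite{openai}. These are covering statements, in which the parts of the samples lying outside the target may be discarded. In Theorem \ref{thm:product} those parts must cancel exactly. We use Li's argument to verify the covering hypothesis.

Suprema of Bernoulli processes were characterised by Bednorz and Lata{\l}a \cite{BL}, and we use their theorem in the form given in \cite{LZ}. The truncated chaining in Section \ref{sec:chain} is of the kind used in \cite{LZ} and in Talagrand's decomposition theorems \cite{Tbook}. Merging overlapping local descriptions is the subject of direct product testing, and the resampling step in Section \ref{sec:agree} adapts an idea of Impagliazzo, Kabanets and Wigderson \cite{IKW}. Lemma \ref{lem:dense} is an analogue of the dense model theorem of Green and Tao \cite{GT}.

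Our values of $q$ are very large, and we have not tried to reduce them. Our proof also relies on the product structure, and does not settle the following problem.

\begin{problem}
Does Theorem \ref{thm:main} hold for every centred log-concave measure on $\R^n$?
\end{problem}

\subsection{Overview}
The rest of the article is organised as follows.
\begin{itemize}
\item Section \ref{sec:coupling} collects facts about couplings and mutual information.
\item Section \ref{sec:cube} proves Theorem \ref{thm:cube}.
\item Section \ref{sec:product} proves Theorem \ref{thm:product} and Corollary \ref{cor:shuffle}.
\item Section \ref{sec:sums} proves Theorem \ref{thm:sums}.
\end{itemize}
The letters $c$ and $C$ stand for positive universal constants, whose values may differ between occurrences.

\section{Coupling ideas}\label{sec:coupling}

\subsection{Sums of dependent copies}
Whether $X$ is a sum of $q$ copies of $Y$ depends only on the two laws. We enlarge probability spaces freely, and use the following facts without comment.
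\begin{itemize}
\item Representations of several vectors defined on one space can be chosen conditionally independently given those vectors. They can then be added, or substituted into one another.
\item If the conditional law of $X$ given $Z$ almost surely has such a representation, then, by measurable selection, $X$ has one in which each summand is independent of $Z$.
\item For fixed $q$ the property passes to weak limits in $X$ and $Y$, by Prokhorov's theorem.
\end{itemize}

Call a random vector $x$ in $\R^n$ \emph{multiplicative} if $\E\prod_{i\in J}x_i=0$ for all nonempty $J\subseteq[n]$.

\begin{lem}\label{lem:mult}
A vector with independent centred coordinates in $[-3/2,3/2]$ is a sum of three copies of $U$. A multiplicative vector with values in $[-1,1]^n$ is a sum of nine copies of $U$.
\end{lem}

\begin{proof}
Mao, Wang and Wang \cite[Theorem 5]{MWW} proved that every real random variable $\xi\preceq3U_1$ is a sum of three copies of $U_1$. A centred variable $\xi$ in $[-3/2,3/2]$ satisfies $\xi\preceq\frac32\sigma_1\preceq3U_1$. Applying this independently in each coordinate gives the first claim.

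Given a multiplicative $x$, draw conditionally independent signs $s_i$ with means $x_i$. The vector $s$ is multiplicative, and hence uniform on $\{-1,1\}^n$. Now apply the first claim to $s$ and, conditionally on $x$, to $(x-s)/2$.
\end{proof}

We shall often use the elementary bound
\begin{equation}\label{eq:mgf}
\E e^\xi\le\exp\E\xi^2\qquad\text{if }\E\xi=0\text{ and }|\xi|\le1.
\end{equation}
It shows that $U\delta_Y$ and $\sigma\delta_Y$ are Bernstein with constant one when the sample $Y$ is independent of $U$ and $\sigma$. By convexity, Bernstein constants are subadditive under arbitrary couplings, and are inherited by vectors that are smaller in the convex order.

\subsection{Shuffles, coverings and dense models}
Let $Y,Y'$ be independent samples and let $\sigma$ be independent of them. Their \emph{shuffle} is the pair $(S^+,S^-)$ defined by
\[
S_i^{\sigma_i}:=Y_i,\qquad S_i^{-\sigma_i}:=Y_i'.
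\]
Then $S^+$ and $S^-$ are samples, the three variables $S^+,S^-,\sigma$ are independent, and
\begin{equation}\label{eq:shuffle}
\delta_Y-\delta_{Y'}=\sigma\delta_{S^+}-\sigma\delta_{S^-}.
\end{equation}

The next lemma is a version of Li's coupling theorem \cite{li} for general product spaces. Appendix \ref{app} adapts his proof.

\begin{lem}\label{lem:spread}
If $x$ is $k$-spread for an integer $k$, then $\delta_x$ is covered by $2k$ samples.
\end{lem}

A sample with arbitrary bounded weights need not be Bernstein. It becomes so after subtracting a vector bounded entrywise by $\mu$.

\begin{lem}\label{lem:dense}
Let a sample $T$ and a random vector $w\in[-1,1]^n$ be defined on a finite probability space. There is a random $f\in[-1,1]^\cI$ on the same space such that
\[
w\delta_T-f\mu\preceq2\sigma\delta_Y,
\]
where $Y$ is a sample independent of $\sigma$.
\end{lem}

\begin{proof}
For a random $\theta\in\R^\cI$ on the given space, let $\beta(\theta)$ be the supremum of $\E\ip{\theta}{\sigma\delta_Y}$ over all couplings of $\theta$ with $(\sigma,Y)$. The random vectors on this space that are dominated by $\sigma\delta_Y$ form a compact convex set. Taking conditional expectations shows that its support function is at least $\beta$. The set of all $f\mu$ has support function $\E\ip{|\theta|}{\mu}$. By separation, it suffices to prove
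\[
\E\ip{\theta}{w\delta_T}\le\E\ip{|\theta|}{\mu}+2\beta(\theta).
\]
Let $T'$ be a sample independent of everything else. By \eqref{eq:shuffle},
\[
\E\ip{\theta}{w\delta_T}\le\E\ip{|\theta|}{\mu}+\E\ip{|\theta|}{\delta_T-\delta_{T'}}\le\E\ip{|\theta|}{\mu}+2\beta(|\theta|).
\]
For any function $g$ on the support of $\theta$, and with $v$ ranging over that support,
\begin{align*}
\beta(|\theta|)&\le\E g(\theta)+\E\max_v\big(\ip{|v|}{\sigma\delta_Y}-g(v)\big)\\
&\le\E g(\theta)+\E\max_v\big(\ip{v}{\sigma\delta_Y}-g(v)\big).
\end{align*}
The second line is the contraction principle. One conditions on $Y$ and removes the absolute values one coordinate at a time, using
\[
\max_{v,v'}\big(|v_1|-|v_1'|+h(v)+h(v')\big)\le\max_{v,v'}\big(v_1-v_1'+h(v)+h(v')\big),
\]
which holds for every function $h$. By Kantorovich duality, the infimum of the resulting bound over $g$ is $\beta(\theta)$. Thus $\beta(|\theta|)\le\beta(\theta)$.
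\end{proof}

\subsection{Information and distortion}
We write $I(\cdot\,;\cdot)$ for mutual information. The variational formula for relative entropy gives, for any coupled random variables $V$ and $Z$,
\begin{equation}\label{eq:DV}
\E e^{\Psi(v,Z)}\le1\text{ for every fixed }v\quad\Longrightarrow\quad\E\Psi(V,Z)\le I(V;Z).
\end{equation}

\begin{lem}\label{lem:info}
If $Y$ is a sample and $f$ is a random vector in $[0,1]^\cI$, then
\[
\E\ip{f}{\mu}\le2\E\ip{f}{\delta_Y}+2I(f;Y).
\]
\end{lem}

\begin{proof}
Since $e^{-u}\le1-u/2$ on $[0,1]$, we have $\E\exp(\ip{v}{\mu}/2-\ip{v}{\delta_Y})\le1$ for fixed $v\in[0,1]^\cI$. Apply \eqref{eq:DV}.
\end{proof}

For $t>0$ and $u,v\in\R^n$, put
\[
d_t(u,v):=\sum_{i=1}^n\min\big(1,(u_i-v_i)^2/t^2\big).
\]
Note that $d_t(u,w)\le2d_t(u,v)+2d_t(v,w)$. For a finitely supported law $\rho$ on $\R^n$, define
\[
\mathsf B(\rho):=\max\E\ip{V}{\sigma},\qquad\mathsf R_\rho(t):=\min\big\{I(V;V')+\E d_t(V,V')\big\}.
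\]
The maximum is over couplings of $V\sim\rho$ with $\sigma$, and the minimum is over couplings of $V\sim\rho$ with $V'\sim\rho$. The function $\mathsf R_\rho$ is nonincreasing.

\begin{thm}[Liu and Zadik {\cite[Theorem 2.1]{LZ}}]\label{thm:LZ}
We have $\int_0^\infty\mathsf R_\rho(t)\,\mathrm dt\le C\,\mathsf B(\rho)$.
\end{thm}

\section{Proof of Theorem \ref{thm:cube}}\label{sec:cube}

\subsection{Splitting a bounded martingale}

\begin{prop}\label{prop:split}
There is a universal $c_0>0$ with the following property. Let $M_t=\int_0^tG_s\,\mathrm dB_s$, where $B$ is a Brownian motion in $\R^n$ and $G$ is a progressively measurable matrix process with $\|G_s\|_{\mathrm{op}}\le c_0$. Suppose that $M_t\in[-1,1]^n$ for $t\le1$. Then $M_1$ has the law of a sum of $25$ multiplicative vectors with values in $[-2,2]^n$.
\end{prop}

\begin{proof}
We construct martingales $x^1,\ldots,x^{25}$ with sum $M$, and write $x_i:=(x_i^1,\ldots,x_i^{25})$. We first give a family of constructions in which each $x^g$ has orthogonal coordinates. We then use the remaining freedom to keep the $x^g$ bounded.

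\emph{Step 1: orthogonality.} A \emph{pattern} is a list $P=(P_1,\ldots,P_4)$ of disjoint two-element subsets of $[25]$. Given patterns $P,P'$, join $a\in[4]$ to $b\in[4]$ if $P_a\cap P_b'=\emptyset$. Every vertex of this bipartite graph has degree at least two, so Hall's theorem gives a perfect matching. Hence there is a nonnegative $4\times4$ matrix $\kappa(P,P')$, with all row and column sums equal to $1/4$, such that
\begin{equation}\label{eq:kappa}
\kappa_{ab}(P,P')=0\qquad\text{whenever }P_a\cap P'_b\ne\emptyset.
\end{equation}
By averaging, we may also assume that $\kappa(P',P)=\kappa(P,P')^{\mathsf T}$.

Suppose that for each $i$ we choose predictably a pattern $P^i$, together with probability vectors $\alpha_{i,1},\ldots,\alpha_{i,4}\in\R^{25}$ such that $\alpha_{i,a}$ is supported on $P^i_a$. Let $\Sigma:=GG^{\mathsf T}$, and define a symmetric $4n\times4n$ matrix by
\[
\Gamma_{(i,a),(j,b)}:=\Sigma_{ij}\big(\kappa_{ab}(P^i,P^j)-\tfrac1{16}\big).
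\]
Let $\Pi$ be the orthogonal projection onto the vectors whose four entries $(i,1),\ldots,(i,4)$ sum to zero for each $i$. Then $\Gamma=\Pi\Gamma\Pi$. Grouping the indices $i$ and $j$ by their patterns writes $\Gamma$ as a sum of boundedly many tensor products of a submatrix of $\Sigma$ with a bounded matrix. Thus $\|\Gamma\|_{\mathrm{op}}\le C_1c_0^2$ for a universal $C_1$, and $\Gamma+C_1c_0^2\Pi$ is positive semidefinite.

Let $B'$ be an independent Brownian motion in $\R^{4n}$. Starting from zero, define
\[
\mathrm d\zeta:=(\Gamma+C_1c_0^2\Pi)^{1/2}\,\mathrm dB',\qquad\eta_{i,a}:=\tfrac14M_i+\zeta_{i,a},\qquad\mathrm dx_i:=\sum_{a=1}^4\alpha_{i,a}\,\mathrm d\eta_{i,a},
\]
where $M_i$ now denotes the $i$th coordinate process. Since $\sum_a\zeta_{i,a}=0$, we have $\sum_gx^g=M$. For $i\ne j$, the covariation of $\eta_{i,a}$ and $\eta_{j,b}$ has rate $\Sigma_{ij}\kappa_{ab}(P^i,P^j)$. So by \eqref{eq:kappa},
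\[
\mathrm d[x_i^g,x_j^g]=\Sigma_{ij}\sum_{a,b}\alpha_{i,a}(g)\,\alpha_{j,b}(g)\,\kappa_{ab}(P^i,P^j)\,\mathrm dt=0.
\]
Each $x_i^g$ has quadratic variation rate at most $Cc_0^2$, so all its moments are bounded independently of our choices. By It\^o's formula, $\prod_{i\in J}x_i^g$ is a martingale for every $J$. Thus $x^g(1)$ is multiplicative.

\emph{Step 2: boundedness.} Fix an even $C^2$ function $\psi$ with bounded second derivative, which vanishes on $[-1,1]$, is nondecreasing on $[0,\infty)$, and has $\psi(2)=1$. For $z\in\R^{25}$ put $\Psi(z):=\sum_g\psi(z_g)$.

Suppose that $\|z\|_\infty\le2$ and $|\sum_gz_g|\le1$. If exactly $r$ entries of $z$ are at least $-1$, then $-1\le2r-(25-r)$, so $r\ge8$. Thus $\psi'(z_g)\ge0$ for at least eight indices, and likewise $\psi'(z_g)\le0$ for at least eight. We can therefore find four disjoint pairs, each containing one index of each kind. Each such pair supports a probability vector orthogonal to $\nabla\Psi(z)$.

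Fix a mesh $h>0$. At each time in $h\mathbb Z\cap[0,1)$, choose $P^i$ and the $\alpha_{i,a}$ in this way with $z=x_i$, provided that $\|x_i\|_\infty\le2$. Otherwise make a fixed arbitrary choice. Keep these choices until the next grid time, and write $\underline t$ for the last grid time before $t$.

Fix $i$, and let $\tau$ be the first time at which $\|x_i\|_\infty=2$. Before time $\tau$, the increment $\mathrm dx_i(t)$ is orthogonal to $\nabla\Psi(x_i(\underline t))$. So It\^o's formula gives
\[
\Psi(x_i(\tau\wedge1))\le\int_0^{\tau\wedge1}\big\langle\nabla\Psi(x_i(t))-\nabla\Psi(x_i(\underline t)),\,\mathrm dx_i(t)\big\rangle+C_2c_0^2,
\]
with $C_2$ universal. Choose $c_0$ so that $C_2c_0^2\le1/2$. The stochastic integral has second moment $O(h)$, since $\nabla\Psi$ is Lipschitz. On $\{\tau\le1\}$ the left side is at least one. Hence $\PP(\tau\le1)=O(h)$.

Finally let $h\to0$ with $n$ fixed, and take a subsequential weak limit of $(x^1(1),\ldots,x^{25}(1))$. The limiting vectors take values in $[-2,2]^n$, and their sum has the law of $M$ at time one. They are multiplicative by the uniform moment bounds.
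\end{proof}

\subsection{Reduction to a martingale}
We use two known results. The first is the coupling constructed in \cite[Sections 3 and 4]{HST}. Let $V$ be a centred random vector with a density, and let $W'$ be finitely valued with $W'\preceq\lambda V$ for some $\lambda\in(0,1)$. Then there is a coupling with $\E[V\mid W']=W'$ in which each conditional law of $V$ has a log-concave density with respect to the law of $V$. The second is Caffarelli's theorem \cite{caffarelli}: a probability measure with a log-concave density with respect to $\gamma_n$ is the image of $\gamma_n$ under a $1$-Lipschitz map. We combine them as in \cite{song,HST}.

\begin{proof}[Proof of Theorem \ref{thm:cube}]
Let $V$ be a standard Gaussian vector conditioned to lie in $[-1,1]^n$. Conditioning on its signs shows that $\E|V_1|\,\sigma\preceq V$. Fix an integer $K$ with $K\,\E|V_1|>1$, and couple $V$ with $W':=W/K$ as above.

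Conditionally on $W$, the vector $W'-V$ is centred, takes values in $[-2,2]^n$, and has the law of $F(B_1)$ for a $1$-Lipschitz map $F$. With $(P_t)$ the heat semigroup,
\[
\E[F(B_1)\mid B_s,\ s\le t]=\int_0^t\nabla P_{1-s}F(B_s)\,\mathrm dB_s.
\]
This martingale stays in $[-2,2]^n$, and its integrand has operator norm at most one. After division by a universal integer it satisfies the hypotheses of Proposition \ref{prop:split}. By Lemma \ref{lem:mult}, $W'-V$ is then a sum of a universal number of copies of $U$. The same lemma applies to $V$, and $W=K(V+(W'-V))$.
\end{proof}

\section{Proof of Theorem \ref{thm:product}}\label{sec:product}

\subsection{Carriers and duality}
Let $X$ be Bernstein with constant $m$, and let $|X|\le\delta_{Y^1}+\cdots+\delta_{Y^m}$. Both properties survive conditional expectation on a finite $\sigma$-algebra for which the $Y^s$ are measurable. By taking limits, we may assume that
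\[
\xi:=(X,Y^1,\ldots,Y^m)
\]
is finitely valued.

Introduce samples $Y^0,H$ and uniform sign vectors $\sigma^0,\ldots,\sigma^m$, independent of each other and of $\xi$. For $0\le s\le m$, let $S^s=(S^{s,+},S^{s,-})$ be the shuffle of $Y^s$ and $H$ by $\sigma^s$. The \emph{carriers} are the $2m+3$ samples
\[
\cS:=\{Y^0\}\cup\{S^{s,+},S^{s,-}:0\le s\le m\}.
\]
Write $\omega:=(\xi,Y^0,H,\sigma^0,\ldots,\sigma^m)$.

For $\theta\in\R^\cI$ and $y\in\Omega$, let $\theta[y]:=(\theta(i,y_i))_{i\le n}\in\R^n$. Now let $\theta=\theta(\omega)$ be a random vector in $\R^\cI$. For a carrier $S$, let $\rho_{S,y}$ be the law of $\theta[S]$ given $S=y$, and put
\[
w(\theta):=\sum_{S\in\cS}\sum_{y\in\Omega}\PP(S=y)\,\mathsf B(\rho_{S,y}),\qquad r(t):=\sum_{S\in\cS}\sum_{y\in\Omega}\PP(S=y)\,\mathsf R_{\rho_{S,y}}(t).
\]
By Theorem \ref{thm:LZ},
\begin{equation}\label{eq:area}
\int_0^\infty r(t)\,\mathrm dt\le Cw(\theta).
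\end{equation}

\begin{prop}\label{prop:dual}
For every $\theta=\theta(\omega)$ we have $\E\ip{\theta}{X}\le Cm\,w(\theta)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:product} assuming Proposition \ref{prop:dual}]
For a carrier $S$, let $\mathcal C_S$ be the set of random vectors $W\delta_S$, where $W=W(\omega)$ satisfies $W\preceq\sigma$ conditionally on each value of $S$. This is a compact convex subset of the finite-dimensional space of functions of $\omega$.

Given $\theta$, couple $\sigma$ optimally with $\theta[S]$ conditionally on each value of $S$, and set $W:=\E[\sigma\mid\omega]$. Then $W\delta_S\in\mathcal C_S$, and $\E\ip{\theta}{W\delta_S}=\sum_y\PP(S=y)\mathsf B(\rho_{S,y})$. So the support function of $\sum_S\mathcal C_S$ is at least $w$. Proposition \ref{prop:dual} and the separation theorem give
\[
X=\lceil Cm\rceil\sum_{S\in\cS}W^S\delta_S,\qquad W^S\delta_S\in\mathcal C_S.
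\]
By Theorem \ref{thm:cube}, applied conditionally on $S$, the vector $W^S$ is a sum of a universal number of copies of $U$, each independent of $S$. This represents $X$ as a sum of $O(m^2)$ marked samples.
\end{proof}

\subsection{An agreement theorem}\label{sec:agree}
Each carrier $S$ can describe $\theta[S]$ to accuracy $t$ at an information cost of at most $r(t)$, but its description may depend on $S$ in an arbitrary way. We now replace these descriptions by a single one that carries little information about $\xi$.

\begin{prop}\label{prop:agree}
For each $t>0$ there are a finitely valued random variable $L$, and a random vector $Z\in\R^\cI$ that is a function of $(L,Y^0,H,\sigma^0)$, such that
\[
I(L;\omega)\le r(t)\qquad\text{and}\qquad\E d_t(Z[Y^s],\theta[Y^s])\le Cr(t)\quad\text{for }1\le s\le m.
\]
\end{prop}

\begin{proof}
Write $r:=r(t)$ and $d:=d_t$. For $E\subseteq[n]$, write $d_E$ for the part of the sum defining $d$ with $i\in E$.

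\emph{Step 1: local descriptions.} We define a random table $L=(L_{S,y})_{S\in\cS,\,y\in\Omega}$ whose entries are vectors in $\R^n$. Given $\omega$, the entries are independent. If the carrier $S$ takes the value $y$, draw $L_{S,y}$ from the conditional law of $V'$ given $V=\theta[S]$ in an optimal coupling for $\mathsf R_{\rho_{S,y}}(t)$. Otherwise draw it from $\rho_{S,y}$. Let $F(S)$ be the entry $L_{S,y}$ at $y=S$.

The information $I(L;\omega)$ is at most the expected relative entropy of the conditional law of $L$ with respect to $\bigotimes_{S,y}\rho_{S,y}$. This expectation is the sum of the information terms in $r$. Therefore
\begin{equation}\label{eq:table}
I(L;\omega)+\sum_{S\in\cS}\E d(F(S),\theta[S])\le r.
\end{equation}
Put $F^{s,\pm}:=F(S^{s,\pm})$, which is a function of $(L,S^s)$. Undoing the shuffle, define
\[
a_i^s:=F_i^{s,\sigma_i^s},\qquad b_i^s:=F_i^{s,-\sigma^s_i}.
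\]
By \eqref{eq:table},
\begin{equation}\label{eq:ab}
\E d(a^s,\theta[Y^s])+\E d(b^s,\theta[H])\le r\qquad\text{for }0\le s\le m.
\end{equation}

\emph{Step 2: locality.} Fix $E\subseteq[n]$, and let $G_E:=(L,Y^0,H_E,\sigma^0_E)$. We claim that there is a function $g^E$ of $G_E$ such that
\begin{equation}\label{eq:local}
\E d_E(b^0,g^E)\le Cr.
\end{equation}
Let $(\tilde H,\tilde\sigma^0)$ be a conditionally independent copy of $(H,\sigma^0)$ given $G_E$. Define $\tilde S^0$, $\tilde F^{0,\pm}$, $\tilde a^0$ and $\tilde b^0$ from it, using the same $L$ and $Y^0$. By \eqref{eq:table} and \eqref{eq:ab}, $\E d(a^0,F(Y^0))\le Cr$. The same bound holds for $\tilde a^0$, with the same vector $F(Y^0)$. Hence
\begin{equation}\label{eq:aa}
\E d(a^0,\tilde a^0)\le Cr.
\end{equation}

Let $\PP_0$ be the law that $(Y^0,H,\sigma^0,\tilde H,\tilde\sigma^0)$ would have if the coordinates of $(H,\sigma^0)$ outside $E$ were resampled independently of everything. By the chain rule, the expected relative entropy with respect to $\PP_0$ of the true conditional law of this tuple given $L$ is
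\[
I(L;Y^0,H,\sigma^0)+I(L;H_{E^c},\sigma^0_{E^c}\mid Y^0,H_E,\sigma^0_E)\le2r.
\]
Under $\PP_0$, the coordinates are independent and the two shuffles coincide on $E$. So under $\PP_0$ the vector $\sigma^0_E$ is uniform and independent of $(S^0,\tilde S^0)$. Data processing and the chain rule now give, under the true law,
\[
I(\sigma_E^0;L,S^0,\tilde S^0)\le2r.
\]
Apply Lemma \ref{lem:info} on the product space $\{-1,1\}^E$, with the sample $\sigma^0_E$ and with $f(i,\pm):=d_{\{i\}}(F^{0,\pm},\tilde F^{0,\pm})$. Since $\tilde\sigma^0_E=\sigma^0_E$, it gives
\[
\tfrac12\E d_E(b^0,\tilde b^0)\le2\E d_E(a^0,\tilde a^0)+4r,
\]
which is at most $Cr$ by \eqref{eq:aa}. The vectors $b^0$ and $\tilde b^0$ are conditionally independent given $G_E$. Choosing the best value of $\tilde b^0$ for each value of $G_E$ proves \eqref{eq:local}. We extend $g^E$ arbitrarily to values of $G_E$ of probability zero.

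\emph{Step 3: the global description.} For $i\in E$ put $e(E,i):=\E d_{\{i\}}(b^0,g^E)$. By \eqref{eq:local},
\[
\sum_{E\subseteq[n]}\sum_{i\notin E}e(E\cup\{i\},i)=\sum_{E\subseteq[n]}\sum_{i\in E}e(E,i)\le2^nCr.
\]
Hence there is a partition $[n]=D_1\sqcup D_2$ such that
\[
\sum_{D\in\{D_1,D_2\}}\sum_{i\in D}e(D^c\cup\{i\},i)\le Cr.
\]
For $D\in\{D_1,D_2\}$, $i\in D$ and $a\in\Omega_i$, let $Z(i,a)$ be the $i$th coordinate of $g^{D^c\cup\{i\}}$, evaluated with its argument $H_i$ replaced by $a$. The entries of $Z$ with $i\in D$ are then functions of $(L,Y^0,\sigma^0,H_{D^c})$. Also $\E d(Z[H],b^0)\le Cr$. Two applications of \eqref{eq:ab} give
\begin{equation}\label{eq:ZH}
\E d(Z[H],b^s)\le Cr\qquad\text{for }1\le s\le m.
\end{equation}

\emph{Step 4: transfer from $H$ to $Y^s$.} Fix $s\ge1$ and $D\in\{D_1,D_2\}$. For $i\in D$ set
\[
f(i,\pm):=d_{\{i\}}(Z[S^{s,\pm}],F^{s,\pm}).
\]
This is a function of $L$ and $\Lambda:=(Y^0,\sigma^0,H_{D^c},S^s)$. The vector $\sigma^s_D$ is independent of $\Lambda$, because $H_{D^c}$ is a function of $(S^s,\sigma^s_{D^c})$. Hence
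\[
I(f;\sigma^s_D)\le I(L;\sigma_D^s\mid\Lambda)\le r.
\]
Lemma \ref{lem:info} with the sample $-\sigma_D^s$, together with \eqref{eq:ZH}, gives
\[
\tfrac12\E d_D(Z[Y^s],a^s)\le2\E d_D(Z[H],b^s)+2r\le Cr.
\]
Summing over the two choices of $D$ and using \eqref{eq:ab} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dual}}\label{sec:chain}
Let $M$ bound all entries of $|\theta|$ for all $\omega$. Fix $t_0>2M$ and put $t_j:=2^{-j}t_0$. For each $j\ge0$, take $(L_j,Z_j)$ from Proposition \ref{prop:agree} at scale $t_j$, with the $L_j$ conditionally independent given $\omega$. Since $r$ is nonincreasing, \eqref{eq:area} gives
\begin{equation}\label{eq:sumr}
\sum_{j\ge0}t_jr(t_j)\le Cw(\theta).
\end{equation}
Set $V_0:=0$ and $V_{j+1}:=V_j+\Delta_j$, where $\Delta_j$ is obtained by clipping each entry of $Z_j-V_j$ to $[-t_j,t_j]$. The series $V_\infty:=\sum_j\Delta_j$ converges uniformly.

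Put $Z_{-1}:=0$ and $e_j:=\min(t_j,(\theta-Z_j)^2/t_j)$ for $j\ge-1$. We claim that, entrywise,
\begin{equation}\label{eq:clip}
|\theta-V_\infty|+\sum_{j\ge0}\Delta_j^2/t_j\le C\sum_{j\ge-1}e_j.
\end{equation}
Fix an entry, and note that $|\theta-Z_{-1}|\le t_{-1}/4$. Let $J$ be the first $j\ge0$ with $|\theta-Z_j|>t_j/4$. For $0\le j<J$ we have $|Z_j-Z_{j-1}|\le3t_j/4$. By induction no clipping occurs at these steps, so $V_{j+1}=Z_j$ and $\Delta_j^2/t_j\le2e_j+4e_{j-1}$. If $J=\infty$, then $V_\infty=\theta$. Otherwise $e_J\ge t_J/16$, while $\sum_{j\ge J}\Delta_j^2/t_j\le2t_J$ and $|\theta-V_\infty|\le5t_J/2$. This proves \eqref{eq:clip}.

Sum \eqref{eq:clip} over the entries $(i,Y_i^s)$. Proposition \ref{prop:agree} and \eqref{eq:sumr} give, for $1\le s\le m$,
\begin{equation}\label{eq:energy}
\E\Big\langle|\theta-V_\infty|+\sum_{j\ge0}\Delta_j^2/t_j,\ \delta_{Y^s}\Big\rangle\le Cw(\theta)+CnM^2/t_0.
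\end{equation}

The vector $\Delta_j$ is a function of $L_0,\ldots,L_j$ and of $(Y^0,H,\sigma^0)$, and the latter triple is independent of $\xi$. So
\[
I_j:=I(\Delta_j;\xi)\le I(L_0,\ldots,L_j;\omega)\le\sum_{l=0}^jr(t_l).
\]
By \eqref{eq:sumr}, $\sum_jt_jI_j\le Cw(\theta)$.

Since $\|\Delta_j/t_j\|_\infty\le1$, we may use the Bernstein hypothesis in \eqref{eq:DV}. Doing so, and then applying Lemma \ref{lem:info} with $f=\Delta_j^2/t_j^2$ and the sample $Y^1$, we obtain
\[
\E\ip{\Delta_j}{X}\le mt_j\big(I_j+\E\|\Delta_j/t_j\|_\mu^2\big)\le3mt_jI_j+2m\E\ip{\Delta_j^2/t_j}{\delta_{Y^1}}.
\]
The covering hypothesis gives
\[
\E\ip{\theta-V_\infty}{X}\le\sum_{s=1}^m\E\ip{|\theta-V_\infty|}{\delta_{Y^s}}.
\]
Adding these bounds and using \eqref{eq:energy}, we find $\E\ip{\theta}{X}\le Cm(w(\theta)+nM^2/t_0)$. Letting $t_0\to\infty$ proves Proposition \ref{prop:dual}, and with it Theorem \ref{thm:product}. \qed

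\subsection{Proof of Corollary \ref{cor:shuffle}}
We work in the product space with factors $(\Omega_i^2,\mu_i\otimes\mu_i)$, whose measure we denote by $\bar\mu$. Let $y$ be a sample of $\mu$ independent of $x$. The point $(x,y)$ is $k$-spread for $\bar\mu$.

Let $\|\theta\|_\infty\le1/(2k)$, and let $g$ and $h$ be the averages of $\theta$ and $\theta^2$ over the second letter. Integrating in $y$ using \eqref{eq:mgf}, and then in $x$, gives
\[
\E\exp\ip{\theta}{\delta_{(x,y)}-\bar\mu}\le e^{\ip{h}{\mu}}\,\E\exp\ip{g+h}{\delta_x-\mu}\le\exp\big((1+4k^2)\|\theta\|_{\bar\mu}^2\big).
\]
Order each $\Omega_i$, and let $X$ be the vector $\delta_{(x,y)}-\delta_{(y,x)}$ with all entries $(i,(a,b))$ having $a\ge b$ set to zero. Then $X$ is Bernstein with constant $6k$, and is covered by $4k$ samples by Lemma \ref{lem:spread}. Theorem \ref{thm:product} gives
\[
X=\sum_{j=1}^qU^j\delta_{(T^j,\tilde T^j)}.
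\]

At each entry, the weights $U_i^j$ placed there have an integer sum. If $s_0=0,s_1,s_2,\ldots$ are their partial sums, replace the $l$th weight by $\lfloor u+s_l\rfloor-\lfloor u+s_{l-1}\rfloor$, where $u$ is uniform on $[0,1]$ and is drawn independently for each entry. This preserves the sum and rounds each weight, without bias, to an adjacent integer. The rounded vector $\eta^j\in\{-1,0,1\}^n$ therefore has independent symmetric coordinates, and is independent of $(T^j,\tilde T^j)$.

Apply the linear map that sends the basis vector at $(i,(a,b))$ to the difference of the basis vectors at $(i,a)$ and $(i,b)$. We get
\[
\delta_x-\delta_y=\sum_{j=1}^q\big(\eta^j\delta_{T^j}-\eta^j\delta_{\tilde T^j}\big).
\]
Define $(Z_i^j,Y_i^j)$ to be $(T_i^j,\tilde T_i^j)$, $(\tilde T_i^j,T_i^j)$ or $(T_i^j,T_i^j)$, according as $\eta_i^j$ is $1$, $-1$ or $0$. Then $Z^j$ and $Y^j$ are samples, and the $j$th term equals $\delta_{Z^j}-\delta_{Y^j}$. Take $Z^0:=y$. \qed

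\section{Proof of Theorem \ref{thm:sums}}\label{sec:sums}

\subsection{Preliminaries}
By Strassen's theorem \cite{strassen} we may couple $X$ and $Y$ so that $\E[Y\mid X]=X$. Let $Y^{(M)}$ have the law of $Y$ conditioned to lie in $[-M,M]^n$, and couple it with $Y$ through the quantile functions of the coordinates. Let $\mathcal F_M$ be finite $\sigma$-algebras increasing to the one generated by $X$. Then $Y^{(M)}\to Y$ and $\E[Y^{(M)}\mid\mathcal F_M]\to X$ in $L^1$. We may thus assume that $Y$ is bounded and that $X$ is finitely valued.

The functions $N_i(t):=-\log\PP(|Y_i|>t)$ are convex on $[0,\infty)$ and vanish at zero. Rescale the coordinates so that $N_i(1)=1$. Then
\begin{equation}\label{eq:N}
N_i(t+1)\ge N_i(t)+1\qquad\text{and}\qquad N_i(2t)\ge2N_i(t).
\end{equation}
Let $T_i:=\lceil|Y_i|\rceil$. Let $\lambda_i$ be its law, $\Omega_i\subseteq\{1,2,\ldots\}$ its support, and $h_i:=\E T_i$. From \eqref{eq:N} we obtain $\PP(T_i>a)\le e^{-a}$ for integers $a\ge0$, and
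\begin{equation}\label{eq:lambda}
1\le h_i\le2,\qquad\E T_i^2\le4,\qquad\lambda_i(a)\ge\tfrac12e^{-N_i(a-1)}.
\end{equation}
We also use the size-biased laws $\nu_i(a):=a\lambda_i(a)/h_i$, which satisfy $\nu_i\ge\lambda_i/2$. Let $\lambda$ and $\nu$ be the corresponding product measures. Define $\pi:\R^\cI\to\R^n$ by
\[
\pi(v)_i:=\sum_{a\in\Omega_i}a\,v(i,a),
\]
so that $\pi(u\delta_y)$ is the entrywise product $uy$.

\subsection{Lifting to the space of scales}

\begin{lem}\label{lem:lift}
Let $T^*$ have law $\nu$ and be independent of $U$. Then $X$ is the sum of a universal number of copies of $UT^*$ and a universal number of copies of $U$.
\end{lem}

\begin{proof}
Put $x_i:=\max(1,\lceil|X_i|/2\rceil)\in\Omega_i$. Each $N_i(|Y_i|)$ is a standard exponential variable. By Jensen's inequality and \eqref{eq:N}, for every $J\subseteq[n]$,
\[
\E\exp\sum_{i\in J}N_i(|X_i|/2)\le\prod_{i\in J}\E e^{N_i(|Y_i|)/2}=2^{|J|}.
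\]
If $x_i=a_i$, then $|X_i|/2\ge a_i-1$. Markov's inequality and \eqref{eq:lambda} therefore show that $x$ is $4$-spread for $\lambda$. By Lemma \ref{lem:spread}, $\delta_x$ is covered by eight samples $T^1,\ldots,T^8$ of $\lambda$. Since $|X_i|\le2x_i$, there are $w^s\in[-1,1]^n$ such that
\[
X=\pi(P),\qquad P:=2\sum_{s=1}^8w^s\delta_{T^s}.
\]
Apply Lemma \ref{lem:dense} to each term. By convexity, we obtain a random $f\in[-16,16]^\cI$ with
\begin{equation}\label{eq:model}
P-f\lambda\preceq32\,\sigma\delta_T,
\end{equation}
where $\sigma$ is independent of $T$.

We next replace $f\lambda$ by an unbiased estimate supported on one sample. Take $T^*$ independent of the variables above, and let $P^*$ be the entrywise product $(f\lambda/\nu)\delta_{T^*}$. Its entry at $(i,T^*_i)$ is $h_if(i,T_i^*)/T_i^*$. Given $f$, its blocks $P^*(i,\cdot)$ are independent and its mean is $f\lambda$. Put $Q:=P-P^*$ and $b:=\pi(P^*)$. Then
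\[
X=\pi(Q)+b,\qquad|P^*|\le32\,\delta_{T^*},\qquad\|b\|_\infty\le32.
\]

Consider first $Q$. By \eqref{eq:model} and $\lambda\le2\nu$ (as vectors in $\R^\cI$), the vector $P-f\lambda$ is Bernstein for $\nu$ with constant $64$. So is $P^*-f\lambda$, by \eqref{eq:mgf} applied conditionally on $f$. Thus $Q/128$ is Bernstein with constant one. Moreover, a sample of $\lambda$ is covered by two samples of $\nu$. Indeed, independently for each $i$, place its $i$th coordinate in one of the two at random, and give the other an independent value with law $2\nu_i-\lambda_i$. So $Q/128$ is covered by $17$ samples of $\nu$. By Theorem \ref{thm:product}, $\pi(Q)$ is a sum of a universal number of copies of $UT^*$.

Consider next $b$. Since $Y$ has symmetric independent coordinates and $|Y|\le T$, we have $X\preceq Y\preceq\sigma T$. With \eqref{eq:model}, this gives
\[
\pi(f\lambda)=X-\pi(P-f\lambda)\preceq33\,\sigma T.
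\]
The $T_i$ have uniformly exponential tails. Given $f$, the vector $b-\pi(f\lambda)$ has independent centred coordinates bounded by $64$. It follows that $\E e^{\ip{\theta}{b}}\le e^{C\|\theta\|_2^2}$ whenever $\|\theta\|_\infty\le c$. After division by a universal integer, $b$ therefore satisfies the hypotheses of Theorem \ref{thm:product} for the product of one-point spaces. Hence $b$ is a sum of a universal number of copies of $U$.
\end{proof}

\subsection{Returning to the original law}
Theorem \ref{thm:sums} follows from Lemma \ref{lem:lift} and our final lemma.

\begin{lem}
Each of $UT^*$ and $U$ is a sum of $18$ copies of $Y$.
\end{lem}

\begin{proof}
All three vectors have independent coordinates, so we may treat one coordinate $i$ at a time. Let $\tau$ be either $T_i^*$ or the constant $1$. As $Y_i$ has a symmetric unimodal density, Khinchine's representation shows that it has the law of $U_iR$ for some $R>0$ independent of $U_i$. Clearly $\PP(R>t)\ge e^{-N_i(t)}$.

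For $t\le1$ we have $3\PP(R>t)\ge3/e>1$. For $t\ge1$, the Cauchy--Schwarz inequality, \eqref{eq:lambda} and \eqref{eq:N} give
\[
\PP(T_i^*>3t)\le\E[T_i\mathbf 1_{\{T_i>3t\}}]\le2\,\PP(|Y_i|>2t)^{1/2}\le2e^{-N_i(t)}.
\]
Thus $\PP(\tau>3t)\le\min(1,3\PP(R>t))$ for all $t\ge0$.

The right side is the tail of $\max(R^1,R^2,R^3)$, where $R^l$ is the quantile function of $R$ evaluated at $u+l/3$ modulo one, and $u$ is uniform on $[0,1]$. We may therefore couple these variables, independently of $U_i$, so that $\tau\le3\max_lR^l$. Let $E_l$ be the event that $l$ is the first index with $\tau\le3R^l$. Then
\[
U_i\tau=2\sum_{l=1}^3R^l\xi_l,\qquad\xi_l:=\frac{U_i\tau\mathbf 1_{E_l}}{2R^l}.
\]
Conditionally on $R^l$, the variable $\xi_l$ is centred and bounded by $3/2$. By Lemma \ref{lem:mult}, it is a sum of three copies of $U_i$, each independent of $R^l$. So $R^l\xi_l$ is a sum of three copies of $Y_i$, which gives $18$ copies in total.
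\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:spread}}\label{app}
We follow the argument of Li \cite{li}. Colour the coordinates independently and uniformly with $k$ colours, and let $D$ be one colour class. Then
\begin{equation}\label{eq:onespread}
\PP(J\subseteq D,\ x_J=a_J)\le\prod_{i\in J}\mu_i(a_i)\qquad\text{for all }a\in\Omega,\ J\subseteq[n].
\end{equation}
Say that $y,y'\in\Omega$ \emph{cover} $(D,x)$ if $x_i\in\{y_i,y_i'\}$ for all $i\in D$. It suffices to couple $(D,x)$ with two samples that cover it.

Let $A\subseteq\Omega$ be nonempty, and let $\mathbf 1_A=f=\sum_Jf_J$ be its orthogonal Hoeffding decomposition. Thus $f_J$ depends only on the coordinates in $J$, and has mean zero in each of them. Define signed measures on $\Omega_i^2$ by $m_i:=\mu_i\otimes\mu_i$ for $i\notin D$, and
\[
m_i:=\mu_i\otimes\mu_i-(\delta_{x_i}-\mu_i)\otimes(\delta_{x_i}-\mu_i)\qquad\text{for }i\in D,
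\]
where $\delta_{x_i}$ is the Dirac mass at $x_i$. Their product is supported on pairs that cover $(D,x)$. The integral of $f\otimes f$ against it is $\sum_{J\subseteq D}(-1)^{|J|}f_J(x)^2$. If no two points of $A$ cover $(D,x)$, this integral vanishes, and so
\[
\mu(A)^2\le\sum_{\emptyset\ne J\subseteq D}f_J(x)^2.
\]
By \eqref{eq:onespread}, the right side has expectation at most $\mathrm{Var}(f)\le1-\mu(A)$. Hence two points of $A$ cover $(D,x)$ with probability at least $1-(1-\mu(A))/\mu(A)^2$.

Apply this in $\Omega^N$ to $N$ independent copies of $(D,x)$, which together still satisfy \eqref{eq:onespread}. Let $A$ consist of the $N$-tuples whose empirical measure is within $N^{-1/3}$ of $\mu$ in total variation. As $N\to\infty$, the measure of $A$ tends to one, and the empirical measure of the copies converges in probability to the law of $(D,x)$. We thus obtain lists of $N$ quadruples $(D,x,y,y')$, in each of which $y,y'$ cover $(D,x)$, whose empirical marginals converge to the law of $(D,x)$, to $\mu$ and to $\mu$. Any limit point of their joint empirical measures is the required coupling. \qed

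\end{document}
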